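\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsfonts,amsthm}

\newcommand{\topp}[1]{\left\lceil{#1}\right\rceil}
\newcommand{\bott}[1]{\left\lfloor{#1}\right\rfloor}
\newcommand{\kk}{{\cal K}}
\newcommand{\cc}{{\cal C}}
\newcommand{\dd}{{\cal D}}
\newcommand{\fff}{{\cal F}}
\newcommand{\zz}{{\mathbb Z}}
\newcommand{\qq}{{\mathbb Q}}
\newcommand{\nn}{{\mathbb N}}
\newcommand{\ve}{\varepsilon}
\newcommand{\E}{{\bf E}}
\newcommand{\F}{{\bf F}}
\newcommand{\FP}{{\rm FP}}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\gd}{gd}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Hom}{Hom}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cy}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

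\begin{document}

\title{Diagram groups without completeness: dimension, finiteness and homology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every diagram group of type $\FP_2$ is finitely presented,
has type $\fff_\infty$, and has a rational Poincar\'e series. A finitely
presented diagram group either contains R.\,Thompson's group $F$ or is a
retract of the fundamental group of a compact non-positively curved cube
complex. The geometric and the cohomological dimension of an arbitrary
diagram group both equal the supremum of the ranks of its free Abelian
subgroups. In particular, we solve all parts of a problem of Guba and
Sapir about removing the completeness assumption from their theorems.
\end{abstract}

\tableofcontents

\section{Introduction}

The theory of diagram groups was developed by Guba and Sapir \cite{GS97}
after initial work of Meakin, Sapir and Kilibarda. Farley \cite{Far} proved
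that Squier complexes are classifying spaces for these groups, and that
finite presentations of finite semigroups give groups of type
$\fff_\infty$. A survey of the subject is given by Genevois \cite{Gen25}.

In \cite{GS06}, Guba and Sapir computed the homology of the diagram groups
$G$ of {\em complete\/} directed $2$-complexes, the analogs of complete
rewriting systems. For these groups they proved that the cohomological and
geometric dimensions agree, that $\cd(G)\ge n$ exactly when $G$ contains
$\zz^n$, and that $G$ is free if it contains no $\zz^2$. They also proved that
the Poincar\'e series of $G$ is rational if, in addition, the complex is finite
and has finitely many homotopy classes of paths. Problem 9.15 of \cite{GS06}
asks whether these four theorems hold without completeness. Genevois
\cite{Gen17} gave a positive answer for the theorem about $\zz^2$. As far as we
know, the other three parts have remained open.

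We answer all four questions positively. The three about dimension are
settled by Theorem \ref{dim}. For the Poincar\'e series we remove every
assumption on the complex: the series is rational for all finitely presented
diagram groups (Theorem \ref{ratio}). Under the finiteness assumptions of
\cite{GS06} there is a closed formula for it (Corollary \ref{formula}).

For Theorem \ref{ratio} to make sense, the homology groups of a finitely
presented diagram group must have finite rank. Our main result, Theorem
\ref{main}, says more: {\em every diagram group of type $\FP_2$ is of type
$\fff_\infty$}. The closest earlier result is due to Golan \cite{Gol}. She
proved this for finitely generated closed subgroups of R.\,Thompson's group
$F$ that have finitely many orbits on the dyadic rationals, and stated the
expectation that it holds for all finitely generated closed subgroups. Closed
subgroups of $F$ are diagram groups, so Theorem \ref{main} confirms this.
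Golan shows that in her setting the complex has finitely many classes of
paths, and then applies \cite[Theorem 9.3]{GS06}. As she points out, the number
of classes can be infinite in general, even when the group is cyclic.

Our approach is to fix a finite set of classes and keep only those paths all of
whose subpaths belong to it. This is a condition on {\em pairs\/} of points of
a path. As a result, the corresponding subcomplex of the Squier complex is
still non-positively curved, although it need not be locally convex. A diagram
group of type $\FP_2$ is a retract of the fundamental group of such a
subcomplex. The same construction shows that a finitely presented diagram
group either contains $F$ or has a finite classifying space (Theorem
\ref{dich}).

Several of our tools come from earlier work. The decomposition used in Section
\ref{secdim} is due to Genevois \cite{Gen18}; we add the invariant on which to
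induct. Lemma \ref{raag} is the argument of Haglund and Wise \cite{HW} for
special cube complexes. Lemma \ref{factor} adapts the completion and the
collapsing scheme of \cite[Sections 6 and 9]{GS06}, which go back to
\cite{BG,Br92}. Section \ref{sechom} is a version for Squier complexes of known
computations with free differential algebras \cite{Lem,Golod}.

\section{Squier complexes}
\label{secsq}

A {\em directed $2$-complex\/} $\kk$ is a directed graph with set of edges $\E$,
together with a set $\F$ of (positive) {\em $2$-cells}. Each $f\in\F$ has a top
path $\topp f$ and a bottom path $\bott f$, which are non-empty and have the same
endpoints. The formal inverse $f^{-1}$ has top and bottom interchanged. All paths
in $\kk$ are directed, and there is an empty path at each vertex. Nothing is
assumed to be finite.

Two paths are {\em homotopic\/} if one can be turned into the other by repeatedly
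replacing a subpath $\topp f$ by $\bott f$ or vice versa. The homotopy classes
$[p]$ form a category $\cc$, with products written from left to right. We put
$[f]=[\topp f]=[\bott f]$.

The $n$-cubes of the {\em Squier complex\/} $\Sq(\kk)$ are the words
\begin{equation}
\label{cube}
c=u_0f_1u_1\cdots f_nu_n,
\end{equation}
where the $u_i$ are paths, $f_i\in\F$, and each term ends at the vertex where the
next one starts. The $2n$ faces of $c$ are obtained by replacing one $f_i$ by
$\topp{f_i}$ or by $\bott{f_i}$. Thus the vertices of $\Sq(\kk)$ are the paths of
$\kk$. We orient the edge $ufv$ from $u\topp fv$ to $u\bott fv$, so that opposite
edges of a square have the same orientation. Edge paths in $\Sq(\kk)$ are called
{\em $2$-paths}.

A cube $c$ has a class $[c]\in\cc$, the product of the classes of its terms. The
cubes of class $t$ form a connected component $X_t$ of $\Sq(\kk)$. We put
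$G_t=\pi_1(X_t)$. The {\em diagram group\/} $\dd(\kk,w)$ with base path $w$ is
$G_{[w]}$. If $t$ is the class of an empty path, then $X_t$ is a point.

A vertex of the link of a path $p$ in $\Sq(\kk)$ is a cell $f^{\pm1}$ together
with an occurrence of its top path in $p$. A set of such vertices spans a simplex
if and only if no two of the occurrences share an edge. So the links are flag
complexes. A connected cube complex with flag links is called {\em non-positively
curved}. By Gromov's criterion its universal cover is CAT(0), and hence
contractible; see \cite[Appendix B]{Le} for the infinite-dimensional case. We use
the following known facts.

\begin{description}
\item[S1] $X_t$ is a $K(G_t,1)$, and $G_t$ is torsion-free \cite{Far,GS97}.
\item[S2] Concatenation embeds $G_t\times G_u$ into $G_{tu}$
\cite[Corollary 3.6]{GS06}.
\item[S3] A $2$-path has a diagram, with one cell for each of its edges.
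Cancelling dipoles gives the reduced diagram of a homotopic $2$-path, and this
reduced diagram depends only on the homotopy class \cite[Theorem 2.6]{GS06}. Hence
a $2$-path lifts to a combinatorial geodesic in the universal cover if and only if
its diagram is reduced.
\item[S4] If $t^2=t$ is the class of a non-empty path, then $G_t$ contains $F$
\cite[Theorem 10.1]{GS06}.
\end{description}

We also need standard properties of hyperplanes in CAT(0) cube complexes
\cite{Sa,HW}. Distinct edges at a vertex are dual to distinct hyperplanes, and
they span a square if these hyperplanes cross. The intersection of two crossing
hyperplanes is connected. A combinatorial geodesic crosses each hyperplane at most
once.

The {\em type\/} of a square $u_0f_1u_1f_2u_2$, and of any of its lifts, is the
triple $(f_1,[u_1],f_2)$. Opposite faces of a $3$-cube have the same type.
Therefore all squares of the universal cover $\widetilde X_t$ dual to a given pair
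of hyperplanes have the same type.

\section{Dimension}
\label{secdim}

For $s\in\cc$, let $a(s)$ be the supremum of the numbers $n$ for which
$s=t_1\cdots t_n$ with all the groups $G_{t_i}$ non-trivial. If $G_s$ is trivial,
there are no such factorizations by S2, and we put $a(s)=0$.

\begin{lm}
\label{upper}
If $a(s)=n<\infty$, then $X_s$ is homotopy equivalent to a CW complex of dimension
at most $n$.
\end{lm}

\proof
We use induction on $n$. For $n=0$ the complex $X_s$ is contractible by S1. Let
$n\ge1$. By S2, the set $I=\{t\in\cc\mid G_t\ne1\}$ is an ideal of $\cc$. It
contains $s$ and contains no class of an empty path.

A cube of $X_s$ is a word in the alphabet $\E\sqcup\F$. Taking its shortest prefix
whose class lies in $I$, we write it uniquely as $c'xc''$, where $x\in\E\sqcup\F$,
$[c']\notin I$ and $[c'x]\in I$. Thus the cubes of $X_s$ are partitioned according
to the triples
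\begin{equation}
\label{triple}
(t,x,u),\qquad t\notin I,\quad t[x]\in I,\quad t[x]u=s,
\end{equation}
where $t=[c']$ and $u=[c'']$.

If $x$ is an edge, the cubes with a given triple form a subcomplex isomorphic to
$X_t\times X_u$, and these subcomplexes are pairwise disjoint. If $x=f$ is a
$2$-cell, the open cubes with a given triple fill $X_t\times(0,1)\times X_u$. Write
$\topp f=peq$, where $e$ is an edge, $t[p]\notin I$ and $t[pe]\in I$. Then the top
end of the cylinder $X_t\times[0,1]\times X_u$ is attached to the subcomplex with
triple $(t[p],e,[q]u)$. The bottom end is attached similarly. So $X_s$ is a graph
of spaces, and all its vertex and edge spaces have the form $X_t\times X_u$ with
$t,u$ as in (\ref{triple}).

Here $X_t$ is contractible, since $t\notin I$. Also $a(u)\le n-1$, since
$s=(t[x])u$ and $t[x]\in I$. By induction, we can replace each vertex and edge
space by a homotopy equivalent complex of dimension at most $n-1$, and make the
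attaching maps cellular. This preserves the homotopy type of the graph of spaces,
and the result has dimension at most $n$.
\endproof

\begin{thm}
\label{dim}
For every diagram group $G=G_s$,
$$
\gd(G)=\cd(G)=\sup\{n\mid G\text{ contains }\zz^n\}=a(s).
$$
In particular, $G$ is free if it does not contain $\zz^2$.
\end{thm}

\proof
Let $r$ be the supremum in the statement. By S1 and S2, $a(s)\le r$. The
inequalities $r\le\cd(G)\le\gd(G)$ hold for all groups. By S1 and Lemma
\ref{upper}, $\gd(G)\le a(s)$. If $r\le1$, then $G$ is the fundamental group of a
graph.
\endproof

Thus Theorems 9.12, 9.13 and 9.14 of \cite{GS06} hold for all directed
$2$-complexes.

\section{Bounded paths and finiteness properties}
\label{secfin}

In this section $w$ is a non-empty path in $\kk$, $X=X_{[w]}$, and $G=\pi_1(X,w)$.

\begin{df}
Let $S\subseteq\cc$ and $\Phi\subseteq\F$. A path is {\em $S$-bounded\/} if the
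classes of all its non-empty subpaths belong to $S$. The subcomplex
$\Sq(\kk;S,\Phi)$ of $\Sq(\kk)$ consists of those cubes (\ref{cube}) for which all
the $f_i$ are in $\Phi$ and all the vertices are $S$-bounded. If $w$ is
$S$-bounded, then $X(S,\Phi)$ denotes the component of this subcomplex containing
$w$.
\end{df}

Every finite connected subcomplex of $X$ that contains $w$ lies in some $X(S,\Phi)$
with $S$ and $\Phi$ finite.

\begin{lm}
\label{flag}
$1)$ The complex $X(S,\Phi)$ is non-positively curved.

$2)$ Let $Q$ be a square of $\Sq(\kk)$ with three $S$-bounded corners. If some square
$Q'$ of $\Sq(\kk;S,\Phi)$ has the same type as $Q$, then $Q$ belongs to
$\Sq(\kk;S,\Phi)$.
\end{lm}

\proof
Consider a vertex $p'=u_0r_1u_1\cdots r_nu_n$ of a cube (\ref{cube}), where each
$r_i$ is $\topp{f_i}$ or $\bott{f_i}$, and a non-empty subpath $q$ of $p'$. Say
that $q$ {\em cuts\/} $r_i$ if an endpoint of $q$ is an inner point of this
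occurrence of $r_i$. Then $q$ cuts at most two of the $r_i$. If $q$ does not cut
$r_i$, it either contains $r_i$ or shares no edge with it. In that case, replacing
$r_i$ by the other side of $f_i$ turns $q$ into a homotopic subpath of an adjacent
vertex of the cube.

1) Suppose that $n\ge3$ vertices of the link of $p$ in $X(S,\Phi)$ are pairwise
adjacent. They determine an $n$-cube of $\Sq(\kk)$ with corner $p$. Its $2$-cells
are in $\Phi$, and all its squares at this corner lie in $X(S,\Phi)$. Let $q$ be a
non-empty subpath of a vertex $p'$ of the cube. Change all the $r_i$ not cut by $q$
to the sides that occur in $p$. We obtain a vertex of one of the squares at $p$,
containing a subpath homotopic to $q$. So $[q]\in S$. Hence the whole cube lies in
$X(S,\Phi)$, and the link is flag.

2) The two $2$-cells of $Q$ are those of $Q'$, so they are in $\Phi$. Let
$p'=u_0r_1u_1r_2u_2$ be the fourth corner of $Q$, and let $q$ be a non-empty subpath
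of $p'$. Unless $q$ cuts both $r_1$ and $r_2$, it is homotopic to a subpath of
another corner of $Q$. If it cuts both, then $q=yu_1z$, where $y$ is a suffix of
$r_1$ and $z$ is a prefix of $r_2$. The middle path $u_1'$ of $Q'$ is homotopic to
$u_1$, and $yu_1'z$ is a subpath of a vertex of $Q'$. In both cases $[q]\in S$.
\endproof

\begin{lm}
\label{raag}
The kernel of the natural map $\pi_1(X(S,\Phi))\to G$ embeds into a right-angled
Artin group. Every non-trivial subgroup of this kernel maps onto $\zz$.
\end{lm}

\proof
The kernel is the fundamental group of a component $\widehat X$ of the preimage of
$X(S,\Phi)$ in $\widetilde X$. Let $W$ be the right-angled Artin group generated by
the hyperplanes of $\widetilde X$, in which two generators commute when they are the
two hyperplanes dual to a square of $\widehat X$. Label each oriented edge of
$\widehat X$ by its hyperplane. Reading labels defines a homomorphism
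$\pi_1(\widehat X)\to W$.

Suppose that the label of a closed edge path in $\widehat X$ is trivial in $W$. Then
the label can be reduced to the empty word by deleting subwords $h^{\pm1}h^{\mp1}$
and by interchanging adjacent letters that come from distinct commuting generators.
Two consecutive edges labelled by $h^{\pm1}h^{\mp1}$ form a backtrack. Two
consecutive edges labelled by distinct commuting generators span a square $Q$ of
$\widetilde X$. Three corners of $Q$ are in $\widehat X$, and $Q$ is dual to the same
hyperplanes as some square of $\widehat X$. These two squares have the same type, so
$Q$ lies in $\widehat X$ by Lemma \ref{flag}, part 2). Thus each step of the
reduction is realized by a homotopy in $\widehat X$, and the homomorphism is
injective.

Finitely generated right-angled Artin groups are residually torsion-free nilpotent
\cite{DK}, and $W$ retracts onto the subgroup generated by any finite set of its
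generators. So a non-trivial subgroup of $W$ maps onto a non-trivial finitely
generated torsion-free nilpotent group, and hence onto $\zz$.
\endproof

\begin{lm}
\label{section}
Suppose that $G$ is of type $\FP_2$ over a non-zero commutative ring $k$. Then there
are finite sets $S$ and $\Phi$ such that the map $\pi_1(X(S,\Phi))\to G$ is
surjective and has a section.
\end{lm}

\proof
The group $G$ is finitely generated. Write $G=L/N$ with $L$ free of finite rank $d$.
The exact sequence
$$
0\to N^{\rm ab}\otimes k\to(kG)^d\to kG\to k\to0
$$
shows that the $kG$-module $N^{\rm ab}\otimes k$ is generated by the images of
finitely many elements $r_1,\dots,r_m\in N$. Represent the free generators of $L$ by
loops at $w$. Choose finite $S$ and $\Phi$ such that $X(S,\Phi)$ contains these loops
and null-homotopies of all the $r_i$.

We get a homomorphism $\phi\colon L\to\pi_1(X(S,\Phi))$ that lifts $L\to G$ and kills
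every $r_i$. Hence $\phi(N)^{\rm ab}\otimes k=0$, so $\phi(N)$ does not map onto
$\zz$. But $\phi(N)$ lies in the kernel from Lemma \ref{raag}. Therefore $\phi(N)=1$,
and $\phi$ induces the required section.
\endproof

Next we need collapsing schemes. Such a scheme divides the cubes of a complex into
{\em essential}, {\em redundant\/} and {\em collapsible\/} ones, and provides a
bijection $c\mapsto\hat c$ from the redundant $n$-cubes to the collapsible
$(n+1)$-cubes. The cube $c$ must occur exactly once among the faces of $\hat c$. All
other redundant faces of $\hat c$ must be smaller than $c$ in a fixed partial order
without infinite descending chains. A complex with a collapsing scheme is homotopy
equivalent to a CW complex with one $n$-cell for each essential $n$-cube
(\cite{Br92}, \cite[Lemma 9.1]{GS06}).

\begin{lm}
\label{factor}
If $S$ and $\Phi$ are finite, then the map $\pi_1(X(S,\Phi))\to G$ factors through a
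group of type $\fff_\infty$.
\end{lm}

\proof
We enlarge $\kk$ to a directed $2$-complex $\kk'$. For every class $t$ of non-empty
paths, add a new edge $\bar t$ with the same endpoints as $t$. For every old edge $e$,
add a $2$-cell $g_e$ with top $e$ and bottom $\overline{[e]}$. For every pair of
consecutive new edges $\bar t$, $\bar u$, add a $2$-cell $g_{t,u}$ with top
$\bar t\,\bar u$ and bottom $\overline{tu}$.

Send each $\bar t$ to some path of class $t$ in $\kk$, and each new $2$-cell to some
$2$-path over $\kk$ joining the images of its top and bottom. This defines a morphism
$\kk'\to\kk$ that is the identity on $\kk$. It induces a retraction
$\rho\colon\dd(\kk',w)\to G$ (see \cite[Section 5]{GS06}). Every path of $\kk'$ is
homotopic to a path of $\kk$, so the morphism also identifies the homotopy classes of
paths in $\kk'$ with those in $\kk$.

Let $\Phi'$ consist of $\Phi$ and all the new $2$-cells. Let $Y$ be the component of
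$w$ in $\Sq(\kk';S,\Phi')$. Then $X(S,\Phi)\subseteq Y$, and our map is the
composition
$$
\pi_1(X(S,\Phi))\to\pi_1(Y)\to\dd(\kk',w)\stackrel{\rho}{\to}G.
$$
By Lemma \ref{flag} applied to $\kk'$, the complex $Y$ is aspherical. So it suffices
to find a collapsing scheme on $Y$ with finitely many essential cubes in each
dimension.

Call a path of $\kk'$ {\em irreducible\/} if it is empty or is a single new edge. For
any other path, the shortest prefix that is not irreducible has the form $e$,
$\bar te$ or $\bar t\,\bar u$, where $e$ is an old edge. We call the words $g_e$,
$\bar tg_e$ and $g_{t,u}$ the {\em reducers\/} of these prefixes.

In a cube (\ref{cube}) of $Y$, call the term $u_i$ {\em special\/} if it is not
irreducible. Call the term $f_i$ {\em special\/} if $u_{i-1}f_i$ is a reducer. The cube
is essential if it has no special terms. Otherwise it is redundant if its leftmost
special term is a path, and collapsible if that term is a $2$-cell.

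Let $c$ be redundant, with leftmost special term $u_i$. Define $\hat c$ by replacing
the shortest prefix of $u_i$ that is not irreducible by its reducer. The bottom of the
inserted $2$-cell is a single edge. Hence every subpath of a vertex of $\hat c$ is
homotopic to a subpath of a vertex of $c$, and so $\hat c$ lies in $Y$. The cube
$\hat c$ is collapsible, and the inserted cell is its leftmost special term. The map
$c\mapsto\hat c$ is a bijection: its inverse replaces the leftmost special cell by its
top.

Well-order the edges of $\kk'$ so that new edges precede old ones, and order paths by
ShortLex. The top of each new $2$-cell is then greater than its bottom. Let $m(c)$ be
the greatest vertex of a cube $c$. Compare $n$-cubes by the tuples
$(m(c),|u_n|,\dots,|u_0|)$, ordered lexicographically. There are no infinite descending
chains, and $m(\hat c)=m(c)$. The faces of $\hat c$ are as follows.
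\begin{itemize}
\item Replacing the inserted cell by its top gives $c$. Replacing it by its bottom
gives a cube with smaller $m$.
\item Replacing a cell to the right of the inserted one gives a collapsible cube.
\item Replacing a cell to the left of the inserted one does not increase $m$, keeps
$u_n,\dots,u_{i+1}$, and puts a proper suffix of $u_i$ in the place of $u_i$. The
resulting cube is smaller than $c$.
\end{itemize}
So we have a collapsing scheme on $Y$.

In an essential cube of $Y$, each $u_i$ is empty or equals $\bar t$ with $t\in S$. No
$f_i$ has the form $g_e$, because $u_{i-1}g_e$ would be a reducer. So each $f_i$ is in
$\Phi$ or equals $g_{t,u}$ with $t,u\in S$. There are finitely many such cubes in each
dimension.
\endproof

\begin{thm}
\label{main}
For a diagram group $G$ the following conditions are equivalent.
\begin{enumerate}
\item $G$ is of type $\FP_2$ over some non-zero commutative ring.
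\item $G$ is finitely presented.
\item $G$ is of type $\fff_\infty$.
\end{enumerate}
\end{thm}

\proof
The implications $3\Rightarrow2\Rightarrow1$ hold for all groups. Assume condition 1.
By Lemmas \ref{section} and \ref{factor}, the identity map of $G$ factors through a
group of type $\fff_\infty$. So $G$ is a retract of that group, and type $\fff_\infty$
passes to retracts \cite{Al}.
\endproof

A subgroup $H$ of $F$ is {\em closed\/} if it contains every element of $F$ that agrees
piecewise with elements of $H$. Such a subgroup is a diagram group over its Stallings
$2$-core (see \cite[Section 1]{Gol}). So we obtain the statement anticipated in
\cite{Gol}.

\begin{cy}
Every closed subgroup of $F$ of type $\FP_2$ is of type $\fff_\infty$.
\end{cy}

In the absence of $F$, the complexes $X(S,\Phi)$ are compact. This gives the following
dichotomy.

\begin{thm}
\label{dich}
For a finitely presented diagram group $G$ the following conditions are equivalent.
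\begin{enumerate}
\item $G$ does not contain a copy of $F$.
\item $G$ is a retract of the fundamental group of a compact non-positively curved cube
complex.
\item $G$ has a finite $K(G,1)$.
\item The ranks of the free Abelian subgroups of $G$ are bounded.
\end{enumerate}
\end{thm}

\proof
$1\Rightarrow2$. Take $S$ and $\Phi$ from Lemma \ref{section}. By Lemma \ref{flag}, it
is enough to show that $X(S,\Phi)$ is finite. Let $e_1\cdots e_l$ be a vertex of it.
Colour each pair $0\le i<j\le l$ by the class $[e_{i+1}\cdots e_j]\in S$. If $l$ is large
compared with $|S|$, Ramsey's theorem gives a monochromatic triangle. Its colour $t$
satisfies $t^2=t$ and is a factor of $[w]$. Then $G$ contains $F$ by S4 and S2, a
contradiction. So the vertices of $X(S,\Phi)$ are paths of bounded length. They involve
only the edges that occur in $w$ or in the cells of $\Phi$. Hence there are finitely many
vertices, and finitely many cubes.

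$2\Rightarrow3$. Let $G$ be a retract of such a fundamental group $\pi$. Then a $K(G,1)$
is dominated by a finite complex. By \cite{Wa}, it is homotopy equivalent to a finite
complex provided $\widetilde K_0(\zz G)=0$. This group is a retract of
$\widetilde K_0(\zz\pi)$, which vanishes because $\pi$ is a torsion-free CAT(0) group
\cite{BL}.

The implication $3\Rightarrow4$ is clear. Finally, $4\Rightarrow1$ because $F$ contains
$\zz^n$ for every $n$.
\endproof

\begin{prob}
Is every finitely presented diagram group that does not contain $F$ residually finite?
Does it have a finite index subgroup that embeds into a right-angled Artin group?
\end{prob}

\section{Homology}
\label{sechom}

Let $C$ be the cellular chain complex of $\Sq(\kk)$. Concatenation of cubes makes it a
ring, in which a product is zero when the endpoints do not match. The boundary map
$\partial$ satisfies the graded Leibniz rule, with $\partial e=0$ for $e\in\E$ and
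$\partial f=\bott f-\topp f$ for $f\in\F$. By S1,
$$
H_n:=H_n(C)=\bigoplus_{t\in\cc}H_n(G_t;\zz).
$$
The ring $A=H_0$ has basis $\cc$, and each $H_n$ is an $A$-bimodule. We put $M=H_1$. The
empty path at a vertex $v$ gives an idempotent $1_v$. All left modules $U$ are assumed to
satisfy $U=\bigoplus_v1_vU$, and similarly for right modules.

The symbol $\otimes$ without a subscript denotes the tensor product over
$\bigoplus_v\zz1_v$, so that endpoints must match. We abbreviate $A\otimes U$,
$A\otimes\zz\E\otimes U$ and $A\otimes\zz\F\otimes U$ to $AU$, $A\E U$ and $A\F U$. Each
of them is a direct sum of copies of the groups $1_vU$. For a left $A$-module $U$,
consider the maps
$$
A\F U\stackrel{D}{\longrightarrow}A\E U\stackrel{\psi}{\longrightarrow}AU
\stackrel{\mu}{\longrightarrow}U
$$
given by
\begin{gather*}
\mu(a\otimes y)=ay,\qquad \psi(a\otimes e\otimes y)=a[e]\otimes y-a\otimes ey,\\
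D(a\otimes f\otimes y)=\delta(a,\bott f,y)-\delta(a,\topp f,y),\\
\delta(a,e_1\cdots e_l,y)=\sum_{i=1}^la[e_1\cdots e_{i-1}]\otimes e_i\otimes
e_{i+1}\cdots e_ly.
\end{gather*}
The formulas for $\psi$, $D$ and $\delta$ also make sense for $U=C$, where they define
chain maps.

For $U=A$, the exact sequence in the next theorem is that of Pride and Guba--Sapir; see
\cite{St} for its history and a short proof. The complex $C$ is a Shafarevich complex, and
Golod \cite{Golod} proved that over a free algebra the homology of such a complex is
generated in degrees $0$ and $1$. We need the following precise form of these results, so
we give a proof.

\begin{thm}
\label{tensor}
The bimodule $M$ is projective as a left and as a right $A$-module. For every left
$A$-module $U$ there is a natural exact sequence
\begin{equation}
\label{five}
0\to M\otimes_AU\to A\F U\stackrel{D}{\to}A\E U\stackrel{\psi}{\to}AU
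\stackrel{\mu}{\to}U\to0.
\end{equation}
For every $n\ge1$, multiplication gives an isomorphism $M\otimes_AH_{n-1}\to H_n$.
\end{thm}

\proof
Let $\mu_0\colon AC\to A$ be the chain map that sends $a\otimes c$ to $a[c]$ if $c$ is a
vertex, and to $0$ if $c$ is a cube of positive dimension. Extend $\psi$ to
$A\E C\oplus A\F C$ by $\psi(a\otimes f\otimes c)=-a\otimes fc$.

For $x\in\E\sqcup\F$, the element $\psi(a\otimes x\otimes c)$ equals $-a\otimes xc$ plus
terms in which the second factor is a shorter word. Each non-empty word is uniquely of the
form $xc$. So $\psi$ is injective, and its image is a complement to the span of the
elements $a\otimes1_v$. The map $\mu_0$ kills the image of $\psi$ and is an isomorphism on
this span. Thus $\psi$ identifies $A\E C\oplus A\F C$ with $\Ker\mu_0$.

For a path $p$ we have $\psi\delta(a,p,c)=a[p]\otimes c-a\otimes pc$. It follows that
$$
\partial\psi(a\otimes f\otimes c)=\psi\bigl(D(a\otimes f\otimes c)
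-a\otimes f\otimes\partial c\bigr).
$$
Hence $\Ker\mu_0$ is the mapping cone of $D\colon A\F C\to A\E C$. Its homology is $AH_n$
in degrees $n\ge1$, and is the kernel of $\mu\colon AA\to A$ in degree $0$. The exact
sequence of the cone therefore takes the form
\begin{gather*}
\cdots\to A\E H_n\stackrel{\psi}{\to}AH_n\stackrel{\theta}{\to}A\F H_{n-1}
\stackrel{D}{\to}A\E H_{n-1}\to\cdots\\
\cdots\to AH_1\stackrel{\theta}{\to}A\F A\stackrel{D}{\to}A\E A\stackrel{\psi}{\to}AA
\stackrel{\mu}{\to}A\to0.
\end{gather*}
After a change of sign, $\theta$ is induced by
$a\otimes ufc\mapsto a[u]\otimes f\otimes c$, where $u$ is a path and $f\in\F$.

Let $M'$ be the kernel of $D\colon A\F A\to A\E A$. In the exact sequence
$$
0\to M'\to A\F A\to A\E A\to AA\to A\to0
$$
the last four modules are projective on each side. So the sequence splits on each side,
and $M'$ is projective on each side. Tensoring with $U$ gives (\ref{five}) with $M'$ in
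place of $M$.

Apply this with $U=H_n$ and with $U=H_{n-1}$. We find that the cokernel of
$\psi\colon A\E H_n\to AH_n$ is $H_n$, and that the kernel of $D$ on $A\F H_{n-1}$ is
$M'\otimes_AH_{n-1}$. So $\theta$ induces an isomorphism of bimodules
$\bar\theta\colon H_n\to M'\otimes_AH_{n-1}$. For $n=1$ this identifies $M$ with $M'$. The
formula for $\theta$ gives $\bar\theta(mh)=\bar\theta(m)\otimes h$ for $m\in M$ and
$h\in H_{n-1}$. Hence multiplication is the inverse of $\bar\theta$.
\endproof

Let $b_n(G)$ be the rank of $H_n(G;\zz)$. When all these ranks are finite, the
{\em Poincar\'e series\/} of $G$ is $P_G(z)=\sum_{n\ge0}b_n(G)z^n$.

\begin{cy}
\label{formula}
Suppose that $\kk$ is finite and has finitely many homotopy classes of paths. Define
elements of $A$ by
$$
\sigma=\sum_{t\in\cc}t,\qquad
\nu=\sigma\Bigl(1-\sum_{e\in\E}[e]+\sum_{f\in\F}[f]\Bigr)-1.
$$
Then $\sum_{t\in\cc}P_{G_t}(z)\,t=(1-z\nu)^{-1}\sigma$. In particular, every $P_{G_t}$ is
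rational.
\end{cy}

\proof
Take $U=H_{n-1}$ in (\ref{five}). All terms are graded by $\cc$, and the maps preserve the
grading. By induction on $n$, all terms have finite rank. Put $h_n=\sum_tb_n(G_t)t$. Taking
the alternating sum of the graded ranks gives $h_n=\nu h_{n-1}$, and $h_0=\sigma$. Since
$A$ has finite rank, the coordinates of $(1-z\nu)^{-1}\sigma$ are rational functions.
\endproof

This removes completeness from \cite[Theorem 9.11]{GS06}.

\begin{ex}
a) For $\kk=\langle y\mid y^3=y^2\rangle$ we have $\sigma=1+y+y^2$ and $\nu=2y^2$. So
$b_n(\dd(\kk,y^2))=3\cdot2^n$ for $n\ge1$, in agreement with \cite[Example 9.10]{GS06}.

b) The complex $\kk=\langle x,y\mid xy=x,\ yx=y\rangle$ is not complete. Its classes are
$1$, $x$, $y$, and $\nu=x+y$. Hence $\nu^n\sigma=3\cdot2^{n-1}(x+y)$ for $n\ge1$, and the
Poincar\'e series of $\dd(\kk,x)$ is $(1+z)/(1-2z)$.
\end{ex}

\section{Poincar\'e series}
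\label{secpoin}

Now let $G=G_s$ be an arbitrary finitely presented diagram group, and let $X=X_s$. The ring
$A$ may have infinite rank, so the counting in Corollary \ref{formula} does not apply. We
shall show that the homology of $G$ is nevertheless governed by a finite-dimensional
algebra.

First we change the complex. Let $\kk_s$ have as vertices the pairs $(t,u)$ with $tu=s$. For
each $x\in\E\sqcup\F$ and each factorization $s=t[x]u$, it has an edge or a $2$-cell
$(t,x,u)$ from $(t,[x]u)$ to $(t[x],u)$. The top and bottom paths of $(t,f,u)$ are the
evident lifts of $\topp f$ and $\bott f$. Let $\iota=(1,s)$ and $\tau=(s,1)$, where $1$
stands for the appropriate empty class. Every cube of class $s$ lifts uniquely to a cube of
$\Sq(\kk_s)$ going from $\iota$ to $\tau$, and every such cube is a lift. So we can replace
$\kk$ by $\kk_s$ and assume the following:
\begin{quote}
$\kk$ has vertices $\iota$ and $\tau$ such that $s$ is the only class of paths from $\iota$
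to $\tau$, and every vertex of $\kk$ lies on such a path.
\end{quote}
Then $H_n(G;\zz)=1_\iota H_n1_\tau$.

Call a non-empty closed $2$-path $\gamma$ {\em tight\/} if the diagrams of all its powers are
reduced. These diagrams are the absolutely reduced ones of \cite[Section 15]{GS97}. By S3,
the powers of a tight loop lift to a geodesic line. Attaching a fixed prefix $p$ and a fixed
suffix $q$ to all vertices of $\gamma$ gives a loop $p\gamma q$, which is tight if and only if
$\gamma$ is.

Every homotopically non-trivial loop in $\Sq(\kk)$ is freely homotopic to a tight one. Indeed,
by a theorem of Haglund \cite{Hag}, an automorphism of a CAT(0) cube complex, no power of which
inverts a hyperplane, either fixes a vertex or translates along a combinatorial geodesic line.
Deck transformations act freely and preserve the orientation of edges, so the second case
occurs.

Call $\gamma$ {\em full\/} if it traverses an edge $ufv$ with $u$ empty and an edge $u'f'v'$ with
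$v'$ empty. Removing the longest prefix and suffix that no edge of the loop affects, we can write
every tight loop as $p\gamma q$ with $\gamma$ full and tight. All vertices of a loop $\gamma$ are
paths of $\kk$ with the same two endpoints, which we call the {\em left\/} and the {\em right
end\/} of $\gamma$. Let $V_l$ and $V_r$ be the sets of left and right ends of full tight loops.

\begin{lm}
\label{ends}
The sets $V_l$ and $V_r$ are finite. There are only finitely many classes of paths that start in
$V_r$ and end in $V_l$.
\end{lm}

\proof
Since $G$ is finitely presented, $X$ has a finite connected subcomplex $X'$ for which
$\pi_1(X')\to G$ is surjective and has a section.

Let $\gamma$ be a full tight loop. Choose $p$ and $q$ so that $p\gamma q$ lies in $X$. This loop is
homotopic to $\eta\gamma'\eta^{-1}$, where $\gamma'$ is a loop in $X'$. By S3, the diagram of
$(p\gamma q)^n$ is obtained from that of $\eta\gamma'^n\eta^{-1}$ by cancelling dipoles. Taking
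$n>2|\eta|$, we see that every $2$-cell of $\kk$ used by $\gamma$ is also used by $\gamma'$. Since
$\gamma$ is full, its ends are endpoints of such $2$-cells. Only finitely many $2$-cells occur in
$X'$, so $V_l$ and $V_r$ are finite.

Now let $r$ be a path from the right end of a full tight loop $\gamma_1$ to the left end of a full
tight loop $\gamma_2$. For suitable paths $p$ and $q$, the formula
$(x,y)\mapsto p\,\gamma_1(x)\,r\,\gamma_2(y)\,q$ defines a combinatorial map from a torus $T$ to $X$.
Because the loops are full, some square of $T$ goes to a square of type $\omega=(f_1,[r],f_2)$, for
some $f_1,f_2\in\F$. It suffices to prove that $X'$ contains a square of type $\omega$.

Let $\Omega$ be the $G$-set of pairs of hyperplanes of $\widetilde X$ that cross in squares of type
$\omega$. Define a $G$-equivariant $2$-cochain $\xi$ on $\widetilde X$ with values in the permutation
module $\zz\Omega$ as follows. Its value on a square of type $\omega$, with the orientation given by
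(\ref{cube}), is the pair of hyperplanes dual to that square. Its value on the other squares is $0$.
It takes equal values on opposite faces of each $3$-cube, so it is a cocycle. It defines a class in
$H^2(X;\zz\Omega)$, with local coefficients.

Suppose that $X'$ has no squares of type $\omega$. Then this class vanishes on $X'$. The section lifts
$\pi_1(T)\to G$ to $\pi_1(X')$, and $X$ is aspherical. So the map $T\to X$ is homotopic to a map into
$X'$. Therefore the class of $\xi$ pulls back to zero in $H^2(T;\zz\Omega)$.

On the other hand, $H^2(T;\zz\Omega)$ is the free Abelian group on the $\pi_1(T)$-orbits in $\Omega$.
Under this identification, the pullback is the signed sum of the orbits of the values of $\xi$ on the
squares of a fundamental domain in the plane $\widetilde T$. The horizontal and vertical lines of
$\widetilde T$ map to geodesics, because the loops are tight. Hence different columns of squares give
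different hyperplanes, and so do different rows. A hyperplane cannot occur as the left one in one
square and as the right one in another square dual to the same pair. So different squares of
$\widetilde T$ give different pairs, and different squares of $T$ of type $\omega$ give different
orbits. The sum is non-empty and has no cancellations, which is a contradiction.
\endproof

\begin{thm}
\label{ratio}
The Poincar\'e series of every finitely presented diagram group is a rational function.
\end{thm}

\proof
All the numbers $b_n=b_n(G)$ are finite by Theorem \ref{main}. We tensor $A$ and the $H_n$ with $\qq$
and keep the same notation. By Lemma \ref{ends}, the idempotents
$$
\ve=\sum_{v\in V_r}1_v,\qquad\ve'=\sum_{v\in V_l}1_v
$$
are defined, and the space $\ve A\ve'$ is finite-dimensional. The space $M$ is spanned by the homology
classes of the loops $p\gamma q$ with $\gamma$ full and tight. Hence
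\begin{equation}
\label{gener}
M=M\ve A,\qquad M=A\ve'M.
\end{equation}

Put $\Lambda=\ve A\ve$. Suppose that $P$ is a projective right $A$-module with $P=P\ve A$. Then $P$ is a
direct summand of a direct sum of copies of $\ve A$. So $P\ve$ is a projective right $\Lambda$-module,
and the natural map $P\ve\otimes_\Lambda\ve U\to P\otimes_AU$ is an isomorphism for every left
$A$-module $U$. Both claims are clear for $P=\ve A$ and pass to sums and summands. By Theorem
\ref{tensor} and (\ref{gener}), this applies to $P=\ve M$ and to $P=1_\iota M$.

Consequently the functors
$$
\Theta(U)=\ve M\ve\otimes_\Lambda U,\qquad\Xi(U)=1_\iota M\ve\otimes_\Lambda U
$$
on left $\Lambda$-modules are exact and commute with direct sums. Put $U_n=\ve H_n1_\tau$. The
isomorphism $H_{n+1}\cong M\otimes_AH_n$ gives $U_{n+1}\cong\Theta(U_n)$ and
$H_{n+1}(G;\qq)\cong\Xi(U_n)$. Thus
\begin{equation}
\label{iter}
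b_{n+2}=\dim\Xi(\Theta^n(U_1))\qquad(n\ge0).
\end{equation}

Let $J$ be the annihilator of the left $\Lambda$-module $\ve A\ve'$. Then $B=\Lambda/J$ is a
finite-dimensional algebra. By (\ref{gener}), $J$ annihilates $\ve M=\ve A\ve'M$. So $U_1$ is a
$B$-module, and $\Theta$ takes $B$-modules to $B$-modules.

Let $\Sigma_1,\dots,\Sigma_d$ be the simple $B$-modules, and let $P_1,\dots,P_d$ be their projective
covers. For any $B$-module $U$, define the multiplicities
$$
m_i(U)=\frac{\dim\Hom_B(P_i,U)}{\dim\Hom_B(P_i,\Sigma_i)}\in\nn\cup\{\infty\}.
$$
They are additive on short exact sequences and on arbitrary direct sums. The radical of $B$ is
nilpotent, so $U$ has a finite filtration with semisimple quotients. Applying the exact functors
$\Theta$ and $\Xi$ to this filtration, we get
$$
m_j(\Theta(U))=\sum_im_j(\Theta(\Sigma_i))\,m_i(U),\qquad
\dim\Xi(U)=\sum_i\dim\Xi(\Sigma_i)\,m_i(U),
$$
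with the convention $0\cdot\infty=0$.

By (\ref{iter}), there are a row $\mathbf l$, a $d\times d$ matrix $\mathbf T$ and a column
$\mathbf m$, all with entries in $\nn\cup\{\infty\}$, such that
$b_{n+2}=\mathbf l\,\mathbf T^n\mathbf m$ for all $n\ge0$. Expand the right-hand side as a sum of
products of entries. Since $b_{n+2}$ is finite, each product that has an infinite factor also has a
zero factor. So we may replace every infinite entry by $0$ without changing any of these numbers. Then
$$
P_G(z)=1+b_1z+z^2\,\mathbf l\,(I-z\mathbf T)^{-1}\mathbf m,
$$
which is a rational function.
\endproof

\begin{rk}
Finite generation is not enough in Theorems \ref{main}, \ref{dich} and \ref{ratio}. The wreath product
$\zz\wr\zz$ is a finitely generated diagram group \cite[Section 10]{GS06}. It is not finitely presented,
and its second homology has infinite rank. It contains $\zz^n$ for all $n$ but does not contain $F$.
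\end{rk}

Theorem \ref{ratio} covers all diagram groups of type $\fff_\infty$, the class for which the Poincar\'e
series is introduced in \cite{GS06}. We do not know the answer to the following question.

\begin{prob}
Let $G$ be a diagram group that is not finitely presented, but for which all the ranks $b_n(G)$ are
finite. Must $P_G(z)$ be rational?
\end{prob}

\end{document}
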